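\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\limone}{\varprojlim\nolimits^{1}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
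\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Opp}{Opp}

\title{Semidualities from Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic subgroup of an isotropic, absolutely almost simple group over a global function field of characteristic $p$, and let $d$ be the dimension of the associated Euclidean building. We show that $H^*(\Gamma;R\Gamma)$ is concentrated in dimension $d$ for every commutative ring $R$, and that $\Gamma$ is a $\Z[1/p]$-semiduality group when all of its torsion is $p$-torsion. This proves a conjecture of Studenmund and Wortman, who treated products of trees. We also identify the dualizing module as a completion of a Steinberg representation, resolve it using the rational Tits building, and prove a duality theorem for arbitrary coefficient modules.
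\end{abstract}

\maketitle

\section{Introduction}

\subsection{Arithmetic groups}
Fix a global field $K$ and a finite nonempty set $S$ of places of $K$ that includes the archimedean ones. We write $\cO_S$ for the ring of $S$-integers and $K_v$ for the completion of $K$ at a place $v$. Let $\bG$ be a connected, noncommutative, absolutely almost simple $K$-group. Each $\bG(K_v)$ acts on a symmetric space or Euclidean building $X_v$, and $\bG(\cO_S)$ is a lattice in the group $G=\prod_{v\in S}\bG(K_v)$, which acts on $X=\prod_{v\in S}X_v$.

For number fields, Borel--Serre \cite{BS1,BS2} proved that the torsion-free subgroups of finite index in $\bG(\cO_S)$ are duality groups in the sense of Bieri--Eckmann \cite{BE}. Up to an orientation character, the dualizing module is the tensor product of the Steinberg module of $\bG(K)$ with the top compactly supported cohomology of the product of the buildings among the $X_v$. Their work also covers anisotropic groups over function fields.

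\subsection{Function field case}
From here on $K$ is a global function field of characteristic $p$, the group $\bG$ is $K$-isotropic, and $\Gamma\leq \bG(K)$ is commensurable with $\bG(\cO_S)$. We set
\[
r=\rank_K\bG\geq 1,\qquad d=\dim X=\sum_{v\in S}\rank_{K_v}\bG .
\]
Now $\Gamma$ is not a virtual duality group. It is of type $F_{d-1}$, by the Rank Theorem of Bux--K\"ohl--Witzel \cite{BKW}, but not of type $FP_d$, by Bux--Wortman \cite{BW}. Inverting $p$ does not repair this; see Gandini \cite{Ga}.

Studenmund--Wortman \cite{SW} proposed a substitute. For a commutative ring $R$, they call $\Gamma$ an \emph{$R$-semiduality group of dimension $d$} when
\begin{quote}
$(i)$ $\cd_R\Gamma\leq d$;

\noindent $(ii)$ $\Gamma$ has type $FP_{d-1}$ over $R$;

\noindent $(iii)$ $H^k(\Gamma;R\Gamma)$ vanishes for all $k\neq d$; and

\noindent $(iv)$ the \emph{dualizing module} $D=H^d(\Gamma;R\Gamma)$ is flat over $R$.
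\end{quote}
They show that these conditions give natural maps $H_k(\Gamma;D\otimes_RM)\to H^{d-k}(\Gamma;M)$, which are isomorphisms under finiteness hypotheses on the module $M$. The following is their Conjecture 2, together with the prediction about $D$ that they make after stating it.

\begin{conjecture}[Studenmund--Wortman]\label{conj}
If every torsion element of $\Gamma$ has order a power of $p$, then $\Gamma$ is a $\Z[1/p]$-semiduality group of dimension $d$, and $\bG(K)$ acts on $D$. Moreover, $H^d_c(X;\Z[1/p])$ embeds in $D$, and $D$ is an inverse limit of quotients of $H^d_c(X;\Z[1/p])$.
\end{conjecture}

The main theorem of \cite{SW} is the case in which every $X_v$ is a tree. We are not aware of a proof in the literature for any other case.

\subsection{Main result}
We prove Conjecture~\ref{conj} in full. Throughout, $R$ is a nonzero commutative ring, and spaces have their cohomology taken with coefficients in $R$. We write $\St_S=H^d_c(X)$. By \cite{BS2}, this is the tensor product of the Steinberg representations of the groups $\bG(K_v)$ for $v \in S$.

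An \emph{exhaustion} of $X$ is an increasing sequence of $\Gamma$-invariant, $\Gamma$-cocompact subcomplexes $X_n$ whose union is $X$. An inverse sequence of modules $(A_n)$ is \emph{essentially zero} if for every $n$ there is an $m\geq n$ such that $A_m\to A_n$ is the zero map.

\begin{theorem}\label{t:main}
Let $(X_n)$ be an exhaustion of $X$, and put $D=H^d(\Gamma;R\Gamma)$ and $D_n=H^d_c(X_n)$.
\begin{enumerate}
\item If $k\neq d$, then $H^k(\Gamma;R\Gamma)=0$, and the sequence $(H^k_c(X_n))_n$ is essentially zero.
\item The action of $\Gamma$ on $D$ extends to $\bG(K)$, and the resulting $R\bG(K)$-module depends only on $\bG$, $S$ and $R$. If $R$ is Noetherian, then $D$ is flat over $R$.
\item Each $D_n$ is a quotient of $\St_S$, we have $D=\varprojlim D_n$, and the resulting map $\St_S\to D$ is injective and $\bG(K)$-equivariant.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds.
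\end{theorem}

For example, a finite-index subgroup of $\mathbf{SL}_n(\cO_S)$ that has only $p$-torsion is a $\Z[1/p]$-semiduality group of dimension $(n-1)|S|$. Statements (1)--(3) need no assumption on the torsion in $\Gamma$, and they hold for $R=\Z$.

\subsection{The dualizing module}
Let $\Delta$ be the Tits building of $\bG$ over $K$, and let $\St_K=\widetilde H_{r-1}(\Delta;R)$. For $0\leq j\leq r$, let $\cP_j$ be the set of $K$-parabolic subgroups whose simplex in $\Delta$ has $j$ vertices. Thus $\cP_0=\{\bG\}$, and $\cP_1$ consists of the maximal proper ones.

In Section~\ref{s:red} we attach to each proper $K$-parabolic subgroup $\bP$ a function $\beta_\bP:X\to\R$ whose superlevel sets are intersections of horoballs. Let $N_{\bP,t}\leq\St_S$ be spanned by the classes of the $d$-cells on which $\beta_\bP$ takes a value greater than $t$. For $1\leq j\leq r$ we form the completion
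\[
E_j=\varprojlim_t\bigoplus_{\bP\in\cP_j}\St_S/N_{\bP,t}.
\]

\begin{theorem}\label{t:res}
The module $\bigoplus_{\cP_j}\St_S$ embeds in $E_j$. If $M_j$ denotes the quotient, then there are exact sequences of $R\bG(K)$-modules
\begin{gather*}
0\to\St_K\otimes_R\St_S\to E_r\to\cdots\to E_1\to D\to0,\\
0\to M_r\to\cdots\to M_1\to D/\St_S\to0 .
\end{gather*}
\end{theorem}

The first sequence relates $D$ to $\St_K\otimes\St_S$, which is the module that occurs for number fields. When $r=1$, the second sequence becomes $0\to\St_S\to D\to M_1\to0$. This is the sequence found for products of trees in \cite[Theorem 3]{SW}, except that the direct sum appearing there has to be completed; see Remark~\ref{r:sum}.

\subsection{Further consequences}
If we keep the whole sequence $(D_n)$ and not just its limit, then duality holds with no hypothesis on the coefficients. In the next statement the $D_n$ are regarded as right $R\Gamma$-modules.

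\begin{theorem}\label{t:dual}
Suppose that the order of every finite subgroup of $\Gamma$ is invertible in $R$. For every $k$, every left $R\Gamma$-module $M$, and every right $R\Gamma$-module $N$, there is a natural exact sequence
\[
0\to\limone\Tor^{R\Gamma}_{k+1}(D_n,M)\to H^{d-k}(\Gamma;M)\to\varprojlim\Tor^{R\Gamma}_k(D_n,M)\to0
\]
and a natural isomorphism $H_{d-k}(\Gamma;N)\cong\varinjlim\Ext^k_{R\Gamma}(D_n,N)$.
\end{theorem}

The vanishing in Theorem~\ref{t:main} also has a homotopical form.

\begin{theorem}\label{t:inf}
If $d\geq2$, then $\Gamma$ is $(d-2)$-connected at infinity.
\end{theorem}

Thus $\mathbf{SL}_n(\mathbb F_q[t])$ is simply connected at infinity for all $n\geq4$ and all $q$.

\subsection{Outline of proof}
Sections~\ref{s:hom} and~\ref{s:top} contain standard homological and topological preliminaries. In Section~\ref{s:red} we derive from reduction theory a height function $h$ on $X$ which, deep in the cusps, is locally the maximum of at most $r$ Busemann functions.

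The main step is to build a self-map of the $(d-1)$-skeleton of $X$ that moves points a bounded distance, lowers $h$ wherever $h$ is large, and increases the distance from a base point. A long step in a generic direction has both effects, and in Section~\ref{s:gen} we show that uniformly generic directions can be chosen continuously over the $(d-1)$-skeleton. Because the directions are chosen at infinity, we work with spherical buildings over the infinite fields $K_v$, and the sizes of the residue fields play no role. In Section~\ref{s:push} we iterate the map to contract the relevant cochain complexes below dimension $d$. The theorems are deduced in Section~\ref{s:proofs}.

The passage from $H^*(\Gamma;R\Gamma)$ to the groups $H^*_c(X_n)$ is that of \cite{SW}. For products of trees they show that suitable individual groups $H^k_c(X_n)$ vanish, whereas we use and prove only essential vanishing. Building a map to the boundary one skeleton at a time, by coning to a generic chamber, is an idea from the work of Young \cite{Y} and Leuzinger--Young \cite{LY} on filling functions. Complexes of opposite chambers were studied by Abramenko \cite{Ab}. That a generic step lowers the height is familiar from Eskin--Margulis \cite{EM}. Our use of contractible subcomplexes of $\Delta$ for Theorem~\ref{t:res} is modeled on Orlik's computation of the cohomology of period domains; see \cite{DOR}.

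\section{Homological algebra}\label{s:hom}

Essentially zero sequences are closed under subobjects, quotients and extensions, and both $\varprojlim$ and $\limone$ vanish on them. So a map of inverse sequences with essentially zero kernel and cokernel induces isomorphisms on $\varprojlim$ and $\limone$. We also recall from \cite[\S3.5]{We} that an inverse sequence of cochain complexes $(A^*_n)$ with surjective transition maps gives exact sequences
\begin{equation}\label{e:milnor}
0\to\limone H^{k-1}(A_n^*)\to H^k(\varprojlim A^*_n)\to\varprojlim H^k(A^*_n)\to0 .
\end{equation}

\begin{proposition}\label{p:dual}
Let $P_\bullet$ be a projective resolution of $R$ by left $R\Gamma$-modules, of length $d$. Suppose that it is the union of subcomplexes $P^1_\bullet\subseteq P^2_\bullet\subseteq\cdots$, where each $P^n_k$ is a finitely generated direct summand of $P_k$. Let $F_n=\Hom_{R\Gamma}(P^n_\bullet,R\Gamma)$, and suppose that $(H^k(F_n))_n$ is essentially zero for all $k<d$. Then the conclusions of Theorem~\ref{t:dual} hold with $D_n=H^d(F_n)$.
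\end{proposition}

\begin{proof}
The complex $F_n$ consists of finitely generated projective right modules, and
\[
\Hom_{R\Gamma}(P^n_\bullet,M)=F_n\otimes_{R\Gamma}M,\qquad N\otimes_{R\Gamma}P^n_\bullet=\Hom_{R\Gamma}(F_n,N).
\]
So there are first quadrant spectral sequences, natural in $n$,
\begin{align*}
\Tor_a^{R\Gamma}(H^{d-b}(F_n),M)&\Longrightarrow H^{d-a-b}(\Hom_{R\Gamma}(P^n_\bullet,M)),\\
\Ext^a_{R\Gamma}(H^{d-b}(F_n),N)&\Longrightarrow H_{d-a-b}(N\otimes_{R\Gamma}P^n_\bullet).
\end{align*}
In the first, the terms with $b>0$ are essentially zero. Hence the edge maps $H^{d-k}(\Hom_{R\Gamma}(P^n_\bullet,M))\to\Tor_k^{R\Gamma}(D_n,M)$ have essentially zero kernel and cokernel. Now apply \eqref{e:milnor} to $\Hom_{R\Gamma}(P_\bullet,M)=\varprojlim\Hom_{R\Gamma}(P^n_\bullet,M)$. In the second, the terms with $b>0$ vanish in the direct limit over $n$, and the direct limit of the abutments is $H_{d-a-b}(\Gamma;N)$.
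\end{proof}

\section{From groups to spaces}\label{s:top}

\subsection{The building}
Our references for buildings are \cite{AB} and \cite{T}. Each $X_v$ is an irreducible, locally finite Euclidean building of positive dimension. Their product $X$ is a CAT(0) polysimplicial complex on which $G$ acts properly and cocompactly, and $\Gamma$ acts with finite cell stabilizers. Cells are closed. We write $x_\sigma$ for the barycenter of a cell $\sigma$ and $\mu$ for the largest diameter of a cell, and we fix a base point $o=(o_v)\in X$.

The boundary $\partial X$ is a spherical building of dimension $d-1$, namely the join of the Tits buildings of $\bG$ over the fields $K_v$. The word \emph{chamber} will refer to a closed chamber of a spherical building. A chamber of $\partial X$ corresponds to a tuple $(\bB_v)_{v\in S}$ of minimal $K_v$-parabolic subgroups. We say that it \emph{belongs to} a $K$-parabolic subgroup $\bP$ if $\bB_v\leq\bP$ for all $v$. Every $\bP$ has such a chamber.

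We use cellular approximation in the following form, obtained by applying the usual theorem to one cell at a time. Let $\psi$ be a map from a regular cell complex to $X$ that is cellular on a subcomplex. Then $\psi$ is homotopic, relative to that subcomplex, to a cellular map that sends each cell $\sigma$ into the smallest subcomplex containing $\psi(\sigma)$. In particular, the new image of $\sigma$ lies in the $\mu$-neighborhood of $\psi(\sigma)$.

\subsection{Group ring coefficients}
Following \cite{SW}, let $C^*_{cc}(X)$ be the complex of cellular cochains whose restriction to each $\Gamma$-cocompact subcomplex has finite support. Thus $C^*_{cc}(X)=\varprojlim C^*_c(X_n)$ for any exhaustion. The next lemma is from \cite[\S3]{SW}. We include a proof that allows cell stabilizers to reverse orientations.

\begin{lemma}\label{l:cc}
We have $H^*(\Gamma;R\Gamma)\cong H^*(C^*_{cc}(X))$. The right action of $\gamma\in\Gamma$ on the first group corresponds to the left action of $\gamma^{-1}$ on the second.
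\end{lemma}

\begin{proof}
Each term of the resolution $C_*(X;\Z)\to\Z$ is a sum of modules induced from the orientation characters of finite groups $\Gamma_\sigma$. As a $\Gamma_\sigma$-module, $R\Gamma$ is induced from the trivial subgroup, hence coinduced, and the same is true after twisting by a character. By Shapiro's lemma, $\Ext^q_{\Z\Gamma}(C_k(X;\Z),R\Gamma)=0$ for $q>0$. So the complex $\Hom_{\Z\Gamma}(C_*(X;\Z),R\Gamma)$ computes $H^*(\Gamma;R\Gamma)$. It is isomorphic to $C^*_{cc}(X)$, with a cochain $f$ corresponding to the homomorphism $\sigma\mapsto\sum_\gamma f(\gamma^{-1}\sigma)\gamma$. This formula also gives the last assertion.
\end{proof}

The same formula identifies $\Hom_{R\Gamma}(C_*(X_n;R),R\Gamma)$ with $C^*_c(X_n)$.

\section{Reduction theory}\label{s:red}

The material of this section is a reformulation of Harder's reduction theory \cite{H}; a related formulation in terms of Busemann functions is in \cite{BKW}. We write $O(1)$ for a quantity whose absolute value is bounded in terms of $\bG$, $S$ and the choices fixed in this section.

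\subsection{Algebraic form}
Let $\Ad$ be the adele ring of $K$ and $|\cdot|=\prod_v|\cdot|_v$ the idele norm. We view $G$ as the subgroup of $\bG(\Ad)$ with trivial components outside $S$. Fix a minimal $K$-parabolic subgroup $\bP_0=\bU\mathbf Z$, where $\bU$ is the unipotent radical and $\mathbf Z$ is the centralizer of a maximal $K$-split torus $\mathbf A$. Let $\fa=X_*(\mathbf A)\otimes\R$, let $\alpha_1,\dots,\alpha_r\in\fa^*$ be the simple $K$-roots, and let $W$ be the relative Weyl group, with representatives $n_w\in\bG(K)$. Fix a $W$-invariant inner product on $\fa^*$.

There is a homomorphism $H:\bP_0(\Ad)\to\fa$ such that $\chi(H(q))=\log|\chi(q)|$ for every $K$-character $\chi$ of $\bP_0$. Its image is discrete. We use the following result of Harder \cite{H}; see also \cite{Sp} and \cite[I.2.1]{MW}.

\begin{proposition}\label{p:harder}
There are a compact set $\mathcal K\subseteq\bG(\Ad)$ and a constant $C_0$ such that
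\begin{enumerate}
\item $\bG(\Ad)=\bP_0(\Ad)\mathcal K$;
\item $\bP_0(K)\backslash\ker H$ is compact; and
\item every element of $\bG(\Ad)$ has the form $\gamma qk$, where $\gamma\in\bG(K)$, $k\in\mathcal K$, and $q\in\bP_0(\Ad)$ satisfies $\alpha_i(H(q))\geq-C_0$ for all $i$.
\end{enumerate}
\end{proposition}

Let $\bQ_i\geq\bP_0$ be the maximal $K$-parabolic subgroup whose Levi subgroup omits $\alpha_i$, and let $\bU_i$ be its unipotent radical. Let $V_i=\bigwedge^{\dim\bU_i}\Lie\bG$, and let $y_i\in V_i(K)$ span the top exterior power of $\Lie\bU_i$. Then $\bQ_i$ acts on $y_i$ by a character $\chi_i$. As an element of $\fa^*$, this character is a positive multiple of the $i$th fundamental weight. Let $a_0\in\fa$ satisfy $\alpha_i(a_0)=1$ for all $i$, and put
\[
\nu_i=\chi_i(a_0)>0,\qquad \varpi_i=\chi_i/\nu_i .
\]
The normalization $\varpi_i(a_0)=1$ will be important.

Choose a $K$-basis of $V_i$ consisting of weight vectors for $\mathbf A$. Let $\|\cdot\|_v$ be the maximum norm on $V_i(K_v)$ in this basis, and let $\|\cdot\|=\prod_v\|\cdot\|_v$. For $\bQ=\gamma\bQ_i\gamma^{-1}$ with $\gamma\in\bG(K)$, and for $g\in\bG(\Ad)$, define
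\[
b_\bQ(g)=-\nu_i^{-1}\log\|g^{-1}\gamma y_i\| .
\]
By the product formula this does not depend on $\gamma$. For all $\gamma\in\bG(K)$ we have
\begin{equation}\label{e:equiv}
b_{\gamma\bQ\gamma^{-1}}(\gamma g)=b_\bQ(g).
\end{equation}
Also, as $k$ ranges over any compact subset of $\bG(\Ad)$, the difference $b_\bQ(gk)-b_\bQ(g)$ is bounded independently of $g$ and $\bQ$.

\begin{lemma}\label{l:bruhat}
Let $q\in\bP_0(\Ad)$ and $k\in\mathcal K$. Then $b_{\bQ_i}(qk)=\varpi_i(H(q))+O(1)$. If $\bQ$ is the conjugate of $\bQ_i$ by $un_w$, where $u\in\bU(K)$ and $w\in W$, then
\[
b_\bQ(qk)\leq(w\varpi_i)(H(q))+O(1).
\]
\end{lemma}

\begin{proof}
We may omit $k$, and then the first claim is immediate. For the second, write $q^{-1}u=u_1z^{-1}$ with $u_1\in\bU(\Ad)$ and $z\in\mathbf Z(\Ad)$, so that $H(z)=H(q)$. Then
\[
q^{-1}un_wy_i=\chi_i(n_w^{-1}zn_w)^{-1}\,u_1n_wy_i ,
\]
and $\log|\chi_i(n_w^{-1}zn_w)|=(w\chi_i)(H(q))$. The vector $n_wy_i$ has weight $w\chi_i$, and $u_1n_wy_i$ differs from it by vectors of higher weight. Hence $\|u_1n_wy_i\|\geq\|n_wy_i\|\geq1$, the last inequality by the product formula.
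\end{proof}

By the Bruhat decomposition, Lemma~\ref{l:bruhat} applies to every $\bQ\in\cP_1$.

\subsection{Geometric form}
A unit speed ray $\rho$ in $X_v$ has the Busemann function $x\mapsto\lim_{t\to\infty}(t-\dist(x,\rho(t)))$, whose \emph{center} is $\rho(\infty)$. A \emph{weighted Busemann function} on $X$ is a function
\[
f(x)=\text{const}+\sum_{v\in S}\lambda_vf_v(x_v),
\]
where each $f_v$ is a Busemann function on $X_v$ and each weight $\lambda_v$ is positive. It is \emph{centered in} a chamber $e=(e_v)$ of $\partial X$ if the center of $f_v$ lies in $e_v$ for every $v$.

\begin{lemma}\label{l:buse}
There are weighted Busemann functions $\beta_\bQ$, for $\bQ\in\cP_1$, with weights taken from a finite set, such that $\beta_\bQ$ is centered in every chamber that belongs to $\bQ$, and $\beta_\bQ(go)=b_\bQ(g)+O(1)$ for all $g\in G$.
\end{lemma}

\begin{proof}
Fix $i$ and $v\in S$, and let $\mathbf T\leq\bQ_i$ be a maximal $K_v$-split torus. The character $\chi_i|_{\mathbf T}$ defines a direction in the apartment of $\mathbf T$, pointing to a point of the simplex of $\bQ_i$ in $\partial X_v$. Let $f$ be a Busemann function centered at that point. For $q\in\bQ_i(K_v)$, the number $f(qx)-f(x)$ does not depend on $x$, and it defines a continuous homomorphism $\bQ_i(K_v)\to\R$.

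Such a homomorphism is determined by its restriction to $\mathbf T(K_v)$. Indeed, $\bQ_i(K_v)$ is generated by unipotent elements, which have finite order, and the centralizer of $\mathbf T$, in which $\mathbf T(K_v)$ is cocompact. So a positive multiple $\beta_{i,v}$ of $f$ satisfies
\[
\beta_{i,v}(qx)=\beta_{i,v}(x)+\nu_i^{-1}\log|\chi_i(q)|_v\qquad(q\in\bQ_i(K_v)).
\]
The continuous function $g\mapsto\beta_{i,v}(go_v)+\nu_i^{-1}\log\|g^{-1}y_i\|_v$ therefore descends to the compact space $\bQ_i(K_v)\backslash\bG(K_v)$, and so is bounded. For $\bQ=\gamma\bQ_i\gamma^{-1}$ we take
\[
\beta_\bQ(x)=\sum_{v\in S}\beta_{i,v}(\gamma^{-1}x_v)-\nu_i^{-1}\sum_{v\notin S}\log\|\gamma y_i\|_v .\qedhere
\]
\end{proof}

Fix $\lambda\geq1$ so that all weights of the $\beta_\bQ$ lie in $[\lambda^{-1},\lambda]$. Call a weighted Busemann function \emph{admissible} if its weights lie in this interval. Admissible functions are $\Lambda$-Lipschitz for $\Lambda=\lambda|S|$. For a proper $K$-parabolic subgroup $\bP$, and for $\bG$ itself, we define
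\[
\beta_\bP=\min_{\bQ\in\cP_1,\ \bQ\geq\bP}\beta_\bQ,\qquad\qquad h=\beta_\bG=\sup_{\bQ\in\cP_1}\beta_\bQ .
\]
Note that $\beta_\bP\leq\beta_{\bP'}$ whenever $\bP\leq\bP'$.

\begin{proposition}\label{p:height}
The function $h$ is finite, and hence $\Lambda$-Lipschitz. Furthermore:
\begin{enumerate}
\item There is an $\varepsilon\in(0,1)$ such that for every $x\in X$ there is a minimal $K$-parabolic subgroup $\bP(x)$ with
\[
\beta_\bQ(x)\leq(1-\varepsilon)h(x)+O(1)\quad\text{for all $\bQ\in\cP_1$ not containing $\bP(x)$.}
\]
\item For each $\gamma\in\bG(K)$, the difference $\beta_{\gamma\bP\gamma^{-1}}(\gamma x)-\beta_\bP(x)$ is bounded independently of $x$ and of the $K$-parabolic subgroup $\bP\leq\bG$. The bound is uniform for $\gamma\in\Gamma$.
\item A subset of $X$ has bounded image in $\Gamma\backslash X$ if and only if $h$ is bounded above on it.
\end{enumerate}
\end{proposition}

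\begin{proof}
Suppose that $w\varpi_i\neq\varpi_i$. Since $\varpi_i$ is dominant, $\varpi_i-w\varpi_i=\sum_jm_j\alpha_j$ with all $m_j\geq0$. The inner product of this vector with $\varpi_i$ is positive, so $m_i>0$. Next, write $\alpha_i=\sum_jc_{ij}\varpi_j$. Then $c_{ij}\leq0$ for $j\neq i$, and evaluating at $a_0$ gives $\sum_jc_{ij}=1$.

Choose $\varepsilon\in(0,1)$ smaller than each of the finitely many numbers $m_i$ and $1/c_{ii}$ that arise. Then $\varpi_i-\varepsilon\alpha_i$ is a combination of the $\varpi_j$ whose coefficients are nonnegative and sum to $1-\varepsilon$. So if $a\in\fa$ satisfies $\alpha_j(a)\geq-C_0$ for all $j$, then
\begin{equation}\label{e:gap}
(w\varpi_i)(a)\leq(\varpi_i-\varepsilon\alpha_i)(a)+O(1)\leq(1-\varepsilon)\max_j\varpi_j(a)+O(1).
\end{equation}

Given $x$, choose $g\in G$ with $\dist(x,go)=O(1)$. Write $g=\gamma qk$ as in Proposition~\ref{p:harder}(3), and put $a=H(q)$ and $\bP(x)=\gamma\bP_0\gamma^{-1}$. By \eqref{e:equiv} and Lemmas~\ref{l:bruhat} and~\ref{l:buse}, the $r$ members of $\cP_1$ that contain $\bP(x)$ have $\beta_\bQ(x)=\varpi_i(a)+O(1)$, for $1\leq i\leq r$. Every other member has $\beta_\bQ(x)\leq(w\varpi_i)(a)+O(1)$ for some $i$ and $w$ with $w\varpi_i\neq\varpi_i$. Together with \eqref{e:gap}, this shows that $h(x)$ is finite and proves (1).

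For (2), write $\gamma=\gamma_S\gamma^S$ in $\bG(\Ad)$, separating the places in $S$ from the others. For $g\in G$, equation \eqref{e:equiv} gives $b_{\gamma\bQ\gamma^{-1}}(\gamma_Sg)=b_\bQ(g(\gamma^S)^{-1})$. This differs from $b_\bQ(g)$ by a bounded amount as long as $\gamma^S$ stays in a compact set, which it does for $\gamma\in\Gamma$. This proves (2) for $\bP\in\cP_1$, and the general case follows.

One direction of (3) follows from (2). For the other, suppose $h(x)\leq t$, and keep the notation above. The inequalities $\alpha_i(a)\geq-C_0$ and $\varpi_i(a)\leq t+O(1)$ confine $a$ to a bounded set, hence to a finite set. By Proposition~\ref{p:harder}(2), there is a compact set $\mathcal C\subseteq\bG(\Ad)$, depending only on $t$, with $g\in\gamma'\mathcal C$ for some $\gamma'\in\bG(K)$. Since $g$ is trivial outside $S$, the element $\gamma'^S$ lies in a fixed compact set. So $\gamma'$ lies in one of finitely many cosets $\Gamma\gamma_1,\dots,\gamma_l\in\Gamma\backslash\bG(K)$, and $x$ is a bounded distance from $\Gamma o$.
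\end{proof}

\subsection{The horoballs through a point}
The following lemma is needed only for Theorem~\ref{t:res}. For $x\in X$ and $t\in\R$, let $\Delta(x,t)$ be the full subcomplex of $\Delta$ on the vertices $\bQ$ with $\beta_\bQ(x)>t$.

\begin{lemma}\label{l:contr}
There is a $t_1$ such that $\Delta(x,t)$ is empty or contractible whenever $x\in X$ and $t\geq t_1$.
\end{lemma}

\begin{proof}
Realize the cone over each apartment of $\Delta$ as $\fa^*$, with the vertices of the apartment placed at the vectors $w\varpi_i$. Let $\ell$ be the function on the cone over $\Delta$ that is linear on the cone over each simplex and takes the value $\beta_\bQ(x)-t$ at the vertex $\bQ$. We claim that if $t$ is large, independently of $x$, then $\ell$ is concave on the cone over every apartment.

It is enough to check concavity across the wall between two adjacent chambers $c$ and $c'$ of an apartment. Some $\gamma\in\bG(K)$ carries the standard apartment to this one, with $\bP_0$ going to $c$. The vertex of $c'$ that is not in $c$ is then at $s_i\varpi_i=\varpi_i-\theta_i\alpha_i$, where $s_i$ is a simple reflection and $\theta_i>0$. Choose $g\in G$ with $\dist(x,go)=O(1)$, write $\gamma^{-1}g=qk$ using Proposition~\ref{p:harder}(1), and put $a=H(q)$.

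Let $\ell_c$ be the linear function that agrees with $\ell$ on the cone over $c$. Lemma~\ref{l:bruhat} gives $\ell_c(\varpi_j)=\varpi_j(a-ta_0)+O(1)$ for all $j$, so
\[
\ell_c(s_i\varpi_i)=(s_i\varpi_i)(a)-t+t\theta_i+O(1).
\]
The same lemma gives $\ell(s_i\varpi_i)\leq(s_i\varpi_i)(a)-t+O(1)$. Thus $\ell\leq\ell_c$ on the cone over $c'$ once $t$ is large, which proves the claim.

Give $\Delta$ its CAT(1) metric; this does not change the homotopy type of its subcomplexes. Any two points of $Z=\{\ell>0\}\subseteq\Delta$ lie in a common apartment. By concavity, and because $\ell(0)=0$, they are not antipodal and the geodesic between them lies in $Z$. So $Z$, if nonempty, contracts along geodesics. Finally, $Z$ deformation retracts onto $\Delta(x,t)$ by shrinking to zero the barycentric coordinates of the vertices at which $\ell\leq0$.
\end{proof}

\section{Generic chambers at infinity}\label{s:gen}

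Let $\Ch$ be the space of chambers of $\partial X$. It is a compact homogeneous space for $G$. Let $W_S$ be the Weyl group of $\partial X$. Two opposite chambers $c$ and $e$ lie in the boundary of a unique apartment $\Sigma(c,e)$ of $X$. For $w\in W_S$, let $w(c,e)$ be the chamber of $\partial\Sigma(c,e)$ at Weyl distance $w$ from $c$. We say that $c$ is \emph{$C$-opposite to $e$ at $x$} if $c$ and $e$ are opposite and $\dist(x,\Sigma(c,e))\leq C$.

The set $\Opp$ of opposite pairs is an open $G$-orbit in $\Ch\times\Ch$, and the orbit map $G\to\Opp$ is open, by the structure of the big Bruhat cell. We record three consequences.
\begin{quote}
(a) The map $(c,e)\mapsto w(c,e)$ is continuous on $\Opp$.

\noindent (b) The function $(c,e)\mapsto\dist(o,\Sigma(c,e))$ is locally constant on $\Opp$.

\noindent (c) The pairs that are $C$-opposite at $o$ form a compact set.
\end{quote}
Here (a) follows from equivariance, and (b) holds because the stabilizer of $o$ is open. For (c), the stabilizer of a fixed pair $(c_0,e_0)$ acts cocompactly on $\Sigma(c_0,e_0)$. So the set in question lies in the image of a compact subset of $G$, and it is closed in that image by (b).

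\subsection{Coning to a generic chamber}

\begin{lemma}\label{l:generic}
Let $c_1,\dots,c_M$ and $e_1,\dots,e_N$ be chambers, with each $c_i$ opposite to each $e_j$. Then there is a chamber $c^*$, opposite to all of them, such that every chamber of every apartment $\partial\Sigma(c_i,c^*)$ is opposite to every $e_j$.
\end{lemma}

\begin{proof}
We may work at one place $v$ at a time. Fix a chamber $c_0$ of $\partial X_v$ and look for $c^*$ of the form $gc_0$. The variety $\bG$ is irreducible, and $\bG(K_v)$ is Zariski dense in it because $K_v$ is infinite \cite[18.3]{Bo}. So it suffices to show that each of the finitely many requirements is a nonempty Zariski open condition on $g$. For opposition to a given chamber this is the openness of the big cell.

Now fix $i$, $j$ and $w$, and consider the requirement that $gc_0$ be opposite to $c_i$ and that $w(c_i,gc_0)$ be opposite to $e_j$. After a right translation of $g$ we may assume $c_0=c_i$. Let $\bB$ be the corresponding minimal $K_v$-parabolic subgroup, let $\mathbf N$ be its unipotent radical, and let $\dot w$ and $\dot w_0$ represent $w$ and the longest element of the Weyl group over $K_v$.

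The chamber $gc_i$ is opposite to $c_i$ exactly when $g$ is in the open set $\mathbf N\dot w_0\bB\cong\mathbf N\times\bB$. If $u(g)$ is the $\mathbf N$-coordinate of $g$, then $w(c_i,gc_i)=u(g)\dot wc_i$. This chamber is opposite to $e_j$ exactly when $u(g)\dot w$ lies in a certain left translate of the big cell. So the condition is open.

To see that it can be satisfied, recall that if a chamber is opposite to $e_j$, then all but one of the chambers through any given panel of it are opposite to $e_j$. Since the building is thick, there is a gallery that starts at $c_i$, has as its type a reduced word for $w$, and consists of chambers opposite to $e_j$. Its last chamber is $u\dot wc_i$ for some $u\in\mathbf N(K_v)$, and $g=u\dot w_0$ is as required.
\end{proof}

\begin{lemma}\label{l:uniform}
Given $M\geq0$, $N\geq0$ and $C$, there is a constant $C'$ with the following property. Let $x\in X$, and suppose that each of at most $M$ chambers $c_i$ is $C$-opposite at $x$ to each of at most $N$ chambers $e_j$. Then there is a nonempty $(d-2)$-connected subcomplex $Y\subseteq\partial X$ that contains the $c_i$ and is a union of at most $M|W_S|+1$ chambers, each of which is $C'$-opposite at $x$ to each $e_j$.
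\end{lemma}

\begin{proof}
Since $G$ acts cocompactly on $X$, we may assume $x=o$, at the cost of increasing the constants by a bounded amount. We may also fix the number of chambers of each kind. By (c), the tuples $(c_i;e_j)$ satisfying the hypothesis form a compact set.

For each tuple choose $c^*$ as in Lemma~\ref{l:generic}. By (a) and (b), the same $c^*$ works for all nearby tuples, and the distances from $o$ to the apartments $\Sigma(c^*,e_j)$ and $\Sigma(w(c_i,c^*),e_j)$ are the same for these tuples. By compactness, we can choose $c^*$ for every tuple so that all of these distances are at most a single constant $C'$.

Let $Y=c^*\cup\bigcup_i\partial\Sigma(c_i,c^*)$, and let $z$ be an interior point of $c^*$. The antipode of $z$ in the sphere $\partial\Sigma(c_i,c^*)$ is interior to $c_i$. So every point of the $(d-2)$-skeleton of $Y$ is at distance less than $\pi$ from $z$, and its unique geodesic to $z$ lies in $Y$. These geodesics contract the $(d-2)$-skeleton inside $Y$, so $Y$ is $(d-2)$-connected.
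\end{proof}

\subsection{A field of generic directions}

\begin{proposition}\label{p:field}
There is a constant $C_1$, depending only on $\bG$ and $S$, with the following property. Suppose that each cell $\sigma$ of $X^{(d-1)}$ is assigned a set $\mathcal E(\sigma)$ of at most two chambers of $\partial X$. Then there is a continuous map $\Omega:X^{(d-1)}\to\partial X$ such that, whenever $x\in\sigma$, the point $\Omega(x)$ lies in a chamber that is $C_1$-opposite at $x$ to each member of $\mathcal E(\sigma)$.
\end{proposition}

\begin{proof}
Let $\mathcal E^+(\tau)=\bigcup_{\sigma\supseteq\tau}\mathcal E(\sigma)$. These sets have uniformly bounded size, and $\mathcal E^+(\tau)\subseteq\mathcal E^+(\tau')$ if $\tau'$ is a face of $\tau$. By induction on $k\leq d-1$, we define $\Omega$ on the $k$-skeleton so that each $k$-cell $\tau$ maps into a union $Y_\tau$ of at most $M_k$ chambers, each $C'_k$-opposite at $x_\tau$ to every member of $\mathcal E^+(\tau)$. The constants $M_k$ and $C'_k$ will not depend on $\tau$ or on $\mathcal E$.

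For a vertex, apply Lemma~\ref{l:uniform} with $M=0$ and choose any point of the resulting complex. Now let $\tau$ be a $k$-cell with $1\leq k\leq d-1$. The chambers of the complexes $Y_{\tau'}$, for $\tau'$ a codimension one face of $\tau$, are bounded in number. They are $(C'_{k-1}+\mu)$-opposite at $x_\tau$ to every member of $\mathcal E^+(\tau)$. Lemma~\ref{l:uniform} provides a $(d-2)$-connected complex $Y_\tau$ containing them. As $\partial\tau$ is a sphere of dimension at most $d-2$, the map $\Omega|_{\partial\tau}$ extends to a map $\tau\to Y_\tau$.

We take $C_1=\mu+\max_kC'_k$.
\end{proof}

\section{Cohomology of horoball complements}\label{s:push}

\subsection{Pushing down and out}
For $x\in X$ and $\xi\in\partial X$, let $\rho_{x,\xi}$ be the unit speed ray from $x$ to $\xi$.

\begin{lemma}\label{l:descent}
There is a $\kappa>0$ such that the following holds. If $f$ is an admissible function centered in $e$, and $\xi$ lies in a chamber $c$ that is $C$-opposite to $e$ at $x$, then for all $t\geq0$,
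\[
f(\rho_{x,\xi}(t))\leq f(x)-\kappa t+2\Lambda C .
\]
\end{lemma}

\begin{proof}
Choose $y\in\Sigma(c,e)$ with $\dist(x,y)\leq C$. The ray $\rho_{y,\xi}$ lies in $\Sigma(c,e)$ and has constant velocity $(\xi_v)_{v\in S}$, where $\sum|\xi_v|^2=1$. On this apartment $f$ is affine, with gradient $(\lambda_v\eta_v)_{v\in S}$ for unit vectors $\eta_v$. Both $\eta_v$ and $-\xi_v$ lie in the closed Weyl cone that points to $e_v$.

In an irreducible root system, any two nonzero vectors in a closed Weyl cone make an acute angle. So $\langle\eta_v,\xi_v\rangle\leq-\kappa_0|\xi_v|$ for some $\kappa_0>0$ depending only on $X$. Hence $f$ decreases along $\rho_{y,\xi}$ at a rate of at least $\kappa=\kappa_0/\lambda$. The lemma follows because $\dist(\rho_{x,\xi}(t),\rho_{y,\xi}(t))\leq C$ for all $t$.
\end{proof}

We measure distance from the base point by the proper $\Lambda$-Lipschitz function
\[
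\varrho(x)=\sum_{v\in S}\dist(x_v,o_v).
\]

\begin{proposition}\label{p:push}
There are constants $L$ and $t_0$ such that for every $K$-parabolic subgroup $\bP\leq\bG$, proper or not, there is a cellular map $\phi_\bP:X^{(d-1)}\to X^{(d-1)}$ satisfying, for all $x$,
\begin{enumerate}
\item $\dist(x,\phi_\bP(x))\leq L$;
\item $\varrho(\phi_\bP(x))\geq\varrho(x)+1$; and
\item $\beta_\bP(\phi_\bP(x))\leq\max\{\beta_\bP(x)-1,\,t_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We assign two chambers to each cell $\sigma$ of $X^{(d-1)}$. If $\bP$ is proper, let $e(\sigma)$ be a chamber that belongs to $\bP$. If $\bP=\bG$, let $e(\sigma)$ be a chamber that belongs to the subgroup $\bP(x_\sigma)$ of Proposition~\ref{p:height}(1).

For the second chamber, extend the geodesic from $(x_\sigma)_v$ to $o_v$ to a ray in $X_v$, for each $v \in S$. Let $f_\sigma$ be the sum of the Busemann functions of these rays, each normalized to vanish at $o_v$. Then $f_\sigma$ is admissible, and $\varrho\geq-f_\sigma$ with equality at $x_\sigma$. Let $e'(\sigma)$ be a chamber in which $f_\sigma$ is centered.

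Apply Proposition~\ref{p:field} with $\mathcal E(\sigma)=\{e(\sigma),e'(\sigma)\}$ to obtain $\Omega$. Choose $t>0$ so that
\[
\kappa t=2\Lambda(C_1+2\mu)+1 ,
\]
and define $\psi(x)=\rho_{x,\Omega(x)}(t)$. This is a continuous map $X^{(d-1)}\to X$. Let $\phi=\phi_\bP$ be a cellular approximation of $\psi$ as in Section~\ref{s:top}. If $x\in\sigma$, then $\phi(x)$ is within $\mu$ of $\psi(x')$ for some $x'\in\sigma$. So (1) holds with $L=t+2\mu$. By Lemma~\ref{l:descent}, every admissible $f$ centered in $e(\sigma)$ or in $e'(\sigma)$ satisfies
\begin{equation}\label{e:drop}
f(\phi(x))\leq f(x)-\kappa t+2\Lambda(C_1+\mu)=f(x)-2\Lambda\mu-1\qquad(x\in\sigma).
\end{equation}

Since $-f_\sigma\geq\varrho-2\Lambda\mu$ on $\sigma$, applying \eqref{e:drop} to $f_\sigma$ gives
\[
\varrho(\phi(x))\geq-f_\sigma(\phi(x))\geq\varrho(x)+1,
\]
which is (2). If $\bP$ is proper, then \eqref{e:drop} applies to every $\beta_\bQ$ with $\bQ\geq\bP$, and (3) follows.

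Suppose $\bP=\bG$, and let $x\in\sigma$ and $\bQ\in\cP_1$. If $\bQ\geq\bP(x_\sigma)$, then $\beta_\bQ(\phi(x))\leq h(x)-1$ by \eqref{e:drop}. Otherwise, Proposition~\ref{p:height}(1) gives
\[
\beta_\bQ(\phi(x))\leq\beta_\bQ(x_\sigma)+\Lambda(L+\mu)\leq(1-\varepsilon)h(x)+C_2
\]
for a constant $C_2$ that does not depend on $x$ or $\bQ$. The right side is at most $\max\{h(x)-1,t_0\}$ if we take $t_0=(C_2+1)/\varepsilon$. Taking the supremum over $\bQ$ proves (3).
\end{proof}

\subsection{Contracting cochains}
Let $X_{\bP,t}$ be the union of the cells of $X$ on which $\beta_\bP\leq t$. For $0\leq j\leq r$, define cochain complexes
\[
C^*_j=\bigoplus_{\bP\in\cP_j}C^*_c(X),\qquad
C^*_{j,t}=\bigoplus_{\bP\in\cP_j}C^*_c(X_{\bP,t}),\qquad
\hC^*_j=\varprojlim_tC^*_{j,t}.
\]
An element of $\hC^k_j$ is a family $f=(f_\bP)_{\bP\in\cP_j}$ of $k$-cochains on $X$ with the following property: for every $t$, only finitely many pairs $(\bP,\sigma)$ have both $f_\bP(\sigma)\neq0$ and $\beta_\bP(x_\sigma)\leq t$. In particular $C^*_j\subseteq\hC^*_j$. By Proposition~\ref{p:height}(2), the group $\bG(K)$ acts on $\hC^*_j$ by $(\gamma f)_{\gamma\bP\gamma^{-1}}(\gamma\sigma)=f_\bP(\sigma)$. We write $\delta$ for the coboundary.

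\begin{proposition}\label{p:contract}
Let $0\leq j\leq r$.
\begin{enumerate}
\item The complexes $C^*_j$ and $\hC^*_j$ have cohomology only in dimension $d$.
\item The map $H^d(C^*_j)\to H^d(\hC^*_j)$ is injective, and as an $R$-module $H^d(\hC^*_j)$ is isomorphic to a direct summand of $\hC^d_j$.
\item There is a constant $C_3$ such that $H^k(C^*_{j,t+C_3})\to H^k(C^*_{j,t})$ is zero for all $k<d$ and $t\geq t_0$.
\item We have $H^d(\hC^*_j)=\varprojlim_tH^d(C^*_{j,t})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\bP\in\cP_j$ and write $\phi$ both for $\phi_\bP$ and for the chain map it induces. Apply cellular approximation, relative to the two ends, to the geodesic homotopy from the inclusion $X^{(d-1)}\to X$ to $\phi$. We obtain homomorphisms $T=T_\bP:C_k(X)\to C_{k+1}(X)$, for $k\leq d-1$, such that
\[
\partial T+T\partial=1-\phi
\]
and $T\sigma$ is supported in the $(L+\mu)$-neighborhood of $\sigma$.

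A cell that occurs in the chain $\phi^m\sigma$ is contained in the set $\phi^m(\sigma)$. So Proposition~\ref{p:push} gives a constant $C_3$, independent of $\bP$, with the following property. If $\sigma$ is a cell of $X^{(d-1)}$, if $m\geq0$, and if $\tau$ occurs in $\phi^m\sigma$ or in $T\phi^m\sigma$, then every $y\in\tau$ satisfies
\begin{equation}\label{e:supp}
\varrho(y)\geq\varrho(x_\sigma)+m-C_3,\qquad
\beta_\bP(y)\leq\max\{\beta_\bP(x_\sigma),t_0\}+C_3 .
\end{equation}

For $f\in\hC^{k+1}_j$ with $0\leq k\leq d-1$, define
\[
(sf)_\bP(\sigma)=\sum_{m\geq0}f_\bP(T_\bP\phi_\bP^m\sigma),
\]
and let $s$ be zero on $\hC^0_j$. The sum is finite, because by \eqref{e:supp} the cells involved have bounded $\beta_\bP$ and leave every compact set as $m\to\infty$. For the same reason, a cochain in $\hC^*_j$ vanishes on $\phi_\bP^m\sigma$ for large $m$.

Next, $sf$ lies in $\hC^k_j$. Indeed, suppose that $(sf)_\bP(\sigma)\neq0$ and $\beta_\bP(x_\sigma)\leq t$. By \eqref{e:supp} there is a cell $\tau$ with
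\[
f_\bP(\tau)\neq0,\qquad\beta_\bP(x_\tau)\leq\max\{t,t_0\}+C_3,\qquad\varrho(x_\sigma)\leq\varrho(x_\tau)+C_3 .
\]
The first two conditions leave finitely many pairs $(\bP,\tau)$, and the third then leaves finitely many $\sigma$. The third condition also shows that $s$ carries $C^{k+1}_j$ into $C^k_j$.

For $f\in\hC^k_j$ with $k\leq d-1$, we compute
\[
(\delta sf+s\delta f)_\bP(\sigma)=\sum_{m\geq0}f_\bP\big((T\partial+\partial T)\phi^m\sigma\big)
=\sum_{m\geq0}f_\bP(\phi^m\sigma-\phi^{m+1}\sigma)=f_\bP(\sigma).
\]
Thus $\delta s+s\delta=1$ in dimensions below $d$. This proves (1).

It follows that $\delta s\delta=\delta$ on $\hC^{d-1}_j$, so $\delta s$ is a projection of $\hC^d_j$ onto the coboundaries. Its kernel is a direct summand isomorphic to $H^d(\hC^*_j)$. If $z\in C^d_j$ is a coboundary in $\hC^*_j$, then $z=\delta(sz)$ with $sz\in C^{d-1}_j$. This proves (2).

For (3), take a cocycle in $C^k_{j,t+C_3}$ and extend it by zero to $f\in C^k_j$. Then $(\delta f)_\bP$ vanishes on $X_{\bP,t+C_3}$, so by \eqref{e:supp}, $(s\delta f)_\bP$ vanishes on $X_{\bP,t}$. Hence $f$ and $\delta sf$ have the same image in $C^k_{j,t}$.

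Statement (4) follows from (3) and \eqref{e:milnor}.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Semiduality}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:height}(3), each $X_n$ lies in some $X_{\bG,t}$, and each $X_{\bG,t}$ lies in some $X_n$. Therefore $\hC^*_0=C^*_{cc}(X)$, and Lemma~\ref{l:cc} gives
\[
H^*(\Gamma;R\Gamma)\cong H^*(\hC^*_0).
\]
Statement (1) now follows from parts (1) and (3) of Proposition~\ref{p:contract}.

The complex $\hC^*_0$ and its $\bG(K)$-action were defined without reference to $\Gamma$, which gives the first sentence of (2). As an $R$-module, $\hC^d_0$ is a product of free modules, one for each $\Gamma$-orbit of $d$-cells. Over a Noetherian ring such a product is flat \cite{Ch}. By Proposition~\ref{p:contract}(2), $D$ is a direct summand of it, so $D$ is flat.

The restriction $C^d_c(X)\to C^d_c(X_n)$ is onto and $X$ has no cells of higher dimension, so $\St_S\to D_n$ is onto. The rest of (3) is given by parts (2) and (4) of Proposition~\ref{p:contract}, since $H^d(C^*_0)=\St_S$.

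Finally, suppose that $\Gamma$ has only $p$-torsion, and let $R=\Z[1/p]$. The cell stabilizers are finite $p$-groups, so $C_*(X;R)$ is a projective resolution of $R$ of length $d$. Thus $\cd_R\Gamma\leq d$. The group $\Gamma$ is of type $F_{d-1}$ by \cite{BKW}, hence of type $FP_{d-1}$ over $R$. The remaining assertions of Conjecture~\ref{conj} are contained in (1)--(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dual}]
The hypothesis makes $P_\bullet=C_*(X;R)$ a projective resolution. The subcomplexes $P^n_\bullet=C_*(X_n;R)$ are finitely generated summands in each dimension, and their duals are the complexes $C^*_c(X_n)$. By Theorem~\ref{t:main}(1), Proposition~\ref{p:dual} applies.
\end{proof}

\subsection{Resolving the dualizing module}

\begin{proof}[Proof of Theorem~\ref{t:res}]
For a proper $\bP$, the kernel of $C^d_c(X)\to C^d_c(X_{\bP,t})$ is spanned by the $d$-cells outside $X_{\bP,t}$, so $H^d_c(X_{\bP,t})=\St_S/N_{\bP,t}$. By Proposition~\ref{p:contract}, we therefore have $E_j=H^d(\hC^*_j)$ for $j\geq1$, and $H^d(C^*_j)=\bigoplus_{\cP_j}\St_S$ embeds in it.

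Orient the simplices of $\Delta$ by ordering their vertices by type, and regard $\bG$ as the empty simplex. For $f\in\hC^k_j$ and an oriented $k$-cell $\sigma$ of $X$, put
\[
f(\sigma)=\sum_{\bP\in\cP_j}f_\bP(\sigma)[\bP].
\]
This is a finite chain in the augmented chain complex of $\Delta$, because $\beta_\bP(x_\sigma)\leq h(x_\sigma)$ for all $\bP$. Call the least value of $\beta_\bP(x_\sigma)$ on the support of this chain its \emph{depth}, with the zero chain having infinite depth. Then $\hC^k_j$ consists of those assignments of finite chains to $k$-cells such that, for each $t$, all but finitely many of the chains have depth greater than $t$.

The boundary operator of $\Delta$ does not decrease depth. So it defines $\bG(K)$-equivariant maps of cochain complexes, and we claim that
\begin{equation}\label{e:rows}
0\to\St_K\otimes_RC^*_c(X)\to\hC^*_r\to\cdots\to\hC^*_1\to\hC^*_0\to0
\end{equation}
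is exact. Let $f\in\hC^k_j$ be such that every $f(\sigma)$ is a cycle.

Suppose that $f(\sigma)$ is nonzero and has depth $m>t_1+1$. Then it is supported in $\Delta(x_\sigma,m-1)$. This complex is nonempty; when $j=0$, that is because $h(x_\sigma)=m$. By Lemma~\ref{l:contr} it is contractible. If $j<r$, it follows that $f(\sigma)$ bounds a chain of depth greater than $m-1$. If $j=r$, we have a nonzero top-dimensional cycle in a contractible complex, which is impossible.

There remain finitely many cells $\sigma$ with $f(\sigma)\neq0$. If $j<r$, then for these $f(\sigma)$ bounds in $\Delta$ by the Solomon--Tits theorem, and the chosen fillings together form an element of $\hC^k_{j+1}$ that maps to $f$. If $j=r$, then $f$ is a finitely supported cochain with values in $\St_K$. This proves the claim.

Since $\St_K$ is a free $R$-module, Proposition~\ref{p:contract}(1) shows that every complex in \eqref{e:rows} has cohomology only in dimension $d$. View \eqref{e:rows} as a bounded double complex. Its total complex is acyclic, and its spectral sequence has a single nonzero row, so that row is exact. This row is the first sequence of the theorem.

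Inside it lies the sequence
\[
0\to\St_K\otimes_R\St_S\to\bigoplus_{\cP_r}\St_S\to\cdots\to\bigoplus_{\cP_1}\St_S\to\St_S\to0,
\]
which is exact by the Solomon--Tits theorem. The quotient of the two is the second sequence of the theorem.
\end{proof}

\begin{remark}\label{r:sum}
For $\bQ\in\cP_1$, let $M_\bQ$ be the cokernel of the inclusion $\St_S\to\varprojlim_t\St_S/N_{\bQ,t}$. Then $\gamma M_\bQ=M_{\gamma\bQ\gamma^{-1}}$ for $\gamma\in\bG(K)$, and $\bigoplus_\bQ M_\bQ$ embeds in $M_1$. For products of trees, these are the summands that appear in \cite[Theorem 3]{SW}.

The embedding is not onto. The class of a $d$-cell is nonzero in $\St_S$, since it pairs nontrivially with an apartment through that cell, so $N_{\bQ,t}\neq0$ for all $t$. Choose distinct subgroups $\bQ^{(n)}\in\cP_1$ and nonzero elements $z_n\in N_{\bQ^{(n)},n}$. Placing $z_n$ in the summand indexed by $\bQ^{(n)}$ gives an element of $E_1$ with infinitely many nonzero components, and its class in $M_1$ is not in $\bigoplus_\bQ M_\bQ$. In other words, $\limone$ does not commute with this direct sum.
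\end{remark}

\subsection{Connectivity at infinity}
Assume now that $d\geq2$.

\begin{lemma}\label{l:inf}
For each $n$ there is an $m\geq n$ with the following property. For every compact $\mathcal C\subseteq X$ there is a compact $\mathcal C'\subseteq X$ such that every map $u:S^k\to X_n-\mathcal C'$ with $k\leq d-2$ is null-homotopic in $X_m-\mathcal C$.
\end{lemma}

\begin{proof}
Let $\phi=\phi_\bG$, and choose $t\geq t_0$ with $h\leq t$ on $X_n$. By Proposition~\ref{p:height}(3), some $X_m$ contains $\{h\leq t+\Lambda L\}$. Choose $a$ with $\varrho<a$ on $\mathcal C$, and let $\mathcal C'=\{\varrho\leq a+\Lambda(L+\mu)\}$.

After a homotopy in the smallest subcomplex containing its image, $u$ maps into $X_n\cap X^{(k)}$ and $\varrho\circ u\geq a+\Lambda L$. As $X$ is contractible, $u$ extends to a map $\bar u$ of the $(k+1)$-ball into $X^{(d-1)}$. By Proposition~\ref{p:push}, for large $l$ the image of $\phi^l\bar u$ lies in $\{h\leq t_0\}\cap\{\varrho\geq a\}$. The geodesic homotopies from $\phi^iu$ to $\phi^{i+1}u$ all lie in $\{h\leq t+\Lambda L\}\cap\{\varrho\geq a\}$. Together these give the required null-homotopy.
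\end{proof}

Omitting $\varrho$ from this argument shows that $X_n\to X_m$ is trivial on homotopy groups in dimensions at most $d-2$. With Brown's criterion \cite{Br}, that gives another proof of the theorem of \cite{BKW} that $\Gamma$ is of type $F_{d-1}$.

\begin{proof}[Proof of Theorem~\ref{t:inf}]
Since $\Gamma$ is of type $F_{d-1}$, it acts freely and cocompactly on a $(d-2)$-connected simplicial complex $Y$ of dimension $d-1$. We must show that for every compact set in $Y$, all spheres of dimension at most $d-2$ that lie outside a larger compact set are null-homotopic outside the given one; see \cite[Chapter 17]{Ge}.

Choose a cellular $\Gamma$-map $f:Y\to X$. It is proper, and its image lies in some $X_n$. Take $m$ from Lemma~\ref{l:inf}, and fix representatives for the finitely many $\Gamma$-orbits of cells of $X_m^{(d-1)}$.

The $(d-2)$-skeleton of any finite subcomplex of $Y$ contracts in a larger finite subcomplex. So by induction on skeleta there are a cellular map $g:X_m^{(d-1)}\to Y$ and a compact set $Y_0\subseteq Y$ such that $g(\gamma\sigma)\subseteq\gamma Y_0$ for all $\gamma\in\Gamma$ and all representatives $\sigma$. Then $g$ is proper, and $gf$ moves points a bounded distance. The same induction gives a homotopy with uniformly bounded tracks from $gf|_{Y^{(d-2)}}$ to the inclusion.

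Let $u$ be a sphere of dimension at most $d-2$ in $Y$ that lies outside a large compact set. We may assume that it lies in $Y^{(d-2)}$. By Lemma~\ref{l:inf} and cellular approximation, $fu$ bounds a ball in $X_m^{(d-1)}$ that avoids any prescribed compact set, provided $u$ is far enough out. The image of that ball under $g$, together with the homotopy from $gfu$ to $u$, is then a null-homotopy of $u$ that avoids the given compact subset of $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} P. Abramenko, \emph{Twin buildings and applications to $S$-arithmetic groups}, Lecture Notes in Math. 1641, Springer, 1996.

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem{BE} R. Bieri and B. Eckmann, \emph{Groups with homological duality generalizing Poincar\'e duality}, Invent. Math. 20 (1973), 103--124.

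\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Grad. Texts in Math. 126, Springer, 1991.

\bibitem{BS1} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem{BS2} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976), 211--232.

\bibitem{Br} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem{BKW} K.-U. Bux, R. K\"ohl and S. Witzel, \emph{Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem}, Ann. of Math. (2) 177 (2013), 311--366.

\bibitem{BW} K.-U. Bux and K. Wortman, \emph{Finiteness properties of arithmetic groups over function fields}, Invent. Math. 167 (2007), 355--378.

\bibitem{Ch} S. U. Chase, \emph{Direct products of modules}, Trans. Amer. Math. Soc. 97 (1960), 457--473.

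\bibitem{DOR} J.-F. Dat, S. Orlik and M. Rapoport, \emph{Period domains over finite and $p$-adic fields}, Cambridge Tracts in Math. 183, Cambridge Univ. Press, 2010.

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004, 431--444.

\bibitem{Ga} G. Gandini, \emph{Bounding the homological finiteness length}, Bull. Lond. Math. Soc. 44 (2012), 1209--1214.

\bibitem{Ge} R. Geoghegan, \emph{Topological methods in group theory}, Grad. Texts in Math. 243, Springer, 2008.

\bibitem{H} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969), 33--54.

\bibitem{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. (2) 193 (2021), 733--792.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge Univ. Press, 1995.

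\bibitem{Sp} T. A. Springer, \emph{Reduction theory over global fields}, Proc. Indian Acad. Sci. Math. Sci. 104 (1994), 207--216.

\bibitem{SW} D. Studenmund and K. Wortman, \emph{Semidualities from products of trees}, Geom. Topol. 22 (2018), 1717--1758. Numbering refers to arXiv:1611.00098.

\bibitem{T} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 29--69.

\bibitem{We} C. A. Weibel, \emph{An introduction to homological algebra}, Cambridge Stud. Adv. Math. 38, Cambridge Univ. Press, 1994.

\bibitem{Y} R. Young, \emph{Lipschitz connectivity and filling invariants in solvable groups and buildings}, Geom. Topol. 18 (2014), 2375--2417.

\end{thebibliography}

\end{document}
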